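# The Humphreys–Verma conjecture is false in every positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we exhibit a projective indecomposable module for the Frobenius kernel of a symplectic group that does not extend to the group. This disproves the Humphreys–Verma conjecture. For every odd prime we also disprove Donkin's conjecture that the tensor product of the Steinberg module with a restricted simple module has a good filtration, and we obtain counterexamples to his tilting module conjecture.

## 1. Introduction

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Write $h$ for its Coxeter number and $G_r$ for its $r$-th Frobenius kernel. For a restricted weight $\xi$, let $Q(\xi)$ be the projective cover of the simple $G_1$-module $L(\xi)$. A $G_r$-module *lifts* if it is the restriction of a rational $G$-module. Let $\mathrm{St}=L((p-1)\rho)$. We consider three conjectures.

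* **(HV)** (Humphreys–Verma [HV], 1973.) Every projective indecomposable $G_r$-module lifts.
* **(TMC)** (Donkin [Do1].) For restricted $\xi$, the tilting module $T(2(p-1)\rho+w_0\xi)$ is a lift of $Q(\xi)$.
* **(St)** (Donkin; see [KN].) For restricted $\xi$, the module $\mathrm{St}\otimes L(\xi)$ has a good filtration.

Statement (St) is equivalent to one direction of Donkin's good $p$-filtration conjecture. The other direction was disproved in [BNPS2]. Statement (TMC) implies both (HV) and (St).

### Previous results

(HV) was proved for $p\ge 3h-3$ by Ballard [Ba] and for $p\ge 2h-2$ by Jantzen [J1]. Bendel, Nakano, Pillen and Sobaje proved all three statements for $p\ge 2h-4$ [BNPS1, BNPS4]. They also found counterexamples to (TMC), all with $p\in\{2,3\}$ [BNPS2, BNPS3].

Those counterexamples left (HV) and (St) open. In the first of them, type $G_2$ with $p=2$, (St) is true, and Donkin and Geranios [DG] recently proved that (HV) is true as well. The survey [BNPS5] of September 2026 reports that (HV) is open and "may well hold in full generality".

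### New results

Let $\omega_i=(1^i,0^{n-i})$ denote the fundamental weights of $\mathrm{Sp}_{2n}$.

**Theorem A.** *The module $Q(\theta)$ does not lift in the following cases.*

1. *$p=2$, $G=\mathrm{Sp}_{12}$ and $\theta=\omega_1+\omega_2$.*
2. *$p$ is odd, $G=\mathrm{Sp}_{4p}$ and*
$$\theta=(p-1)\omega_1+\sum_{j=1}^{p-1}\bigl(\omega_{2j}+(p-3)\omega_{2j+1}\bigr).$$

*Moreover, for every prime $p$, every $n\ge\max(6,2p)$ and every $r\ge1$, some projective indecomposable module for $(\mathrm{Sp}_{2n})_r$ does not lift.*

For $p=3$ the example is $Q(2\omega_1+\omega_2+\omega_4)$ for $\mathrm{Sp}_{12}$.

**Theorem B.** *If $p$ is odd and $n\ge 2p$, then* (St) *is false for $\mathrm{Sp}_{2n}$.*

**Theorem C.** *If $p$ is odd and $n\ge p+1$, then* (TMC) *is false for $\mathrm{Sp}_{2n}$.*

Theorem C is new for $p\ge5$. All our examples have type $C$ and $p<h$, so we do not settle (TMC) in type $A$ or for $p\ge h$.

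These results bear on the Steinberg quotients of [So]. For restricted $\xi$, put
$$t(\xi)=\frac{\operatorname{ch}T((p-1)\rho+\xi)}{\operatorname{ch}\mathrm{St}},\qquad q(\xi)=\frac{\operatorname{ch}\widehat Q((p-1)\rho+w_0\xi)}{\operatorname{ch}\mathrm{St}},$$
where $\widehat Q$ denotes the $G_1T$-projective cover. Achar and Sobaje [AS] showed that, in good characteristic, $t(\xi)$ is given by the stalks of a parity sheaf. Statement (TMC) says that $t(\xi)=q(\xi)$.

By Theorem C, these stalks fail to give $q(\xi)$ for arbitrarily large good primes. By Theorem A, $q(\xi)\operatorname{ch}\mathrm{St}$ need not be the character of any $G$-module that is projective over $G_1$.

### Method

A lift of $Q(\theta)$ gives an exact functor that extracts the "$L(\theta)$-part" of a $G$-module. We construct a module whose image under this functor would receive both an injective map and a nonzero non-injective map from $\Delta(\omega_2)$. A multiplicity count shows that this is impossible.

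For odd $p$, the computations use only Jantzen's sum formula. For $p=2$ we use a short calculation in an exterior algebra and one published dimension of a simple module.

## 2. Conventions and standard facts

Our general reference is [J2]. Modules are finite-dimensional. We write $L(\xi)$, $\Delta(\xi)$, $\nabla(\xi)$ and $T(\xi)$ for the simple, Weyl, induced and indecomposable tilting modules. We write $\chi(\xi)$ for the Weyl character and $M^{(1)}$ for the Frobenius twist.

From now on $G=\mathrm{Sp}_{2n}$, with natural module $V$. Weights lie in $\mathbb Z^n$, and $\rho=(n,\dots,1)$. Put $\omega_0=0$ and $|\xi|=\sum_i\xi_i$. If $\xi'\le\xi$, then each partial sum of $\xi'$ is at most the corresponding partial sum of $\xi$.

A dominant weight $\xi$ is determined by the set $S(\xi)$ of entries of $\xi+\rho$, which consists of $n$ positive integers. It is restricted if and only if consecutive elements of $S(\xi)\cup\{0\}$ differ by at most $p$. The *type* of $\xi$ is the multiset of residues of $S(\xi)$ modulo $p$, each taken up to sign.

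**(F1) Linkage** [J2, II.6]. The composition factors of $\Delta(\xi)$ have highest weights that are $\le\xi$ and of the type of $\xi$. Every module is a direct sum of submodules each involving only one type.

**(F2) Weyl modules** [J2, II.2.12–2.14]. Homomorphisms $\Delta(\xi)\to M$ correspond to *primitive* vectors of weight $\xi$, meaning those fixed by the positive root groups. We have
$$\dim\operatorname{Hom}(\Delta(\xi),M)\le[M:L(\xi)].$$
If two simple modules have a non-split extension, then one of them occurs in the radical of the Weyl module of the other.

**(F3) Filtrations** [J2, II.4 and II.E]. Tensor products and direct summands of modules with a good filtration have a good filtration. The same holds for Weyl filtrations. In a module with a Weyl filtration, a section with maximal highest weight can be taken to be a submodule. The contravariant duality $M\mapsto{}^\tau M$ preserves characters and fixes simple and tilting modules.

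**(F4) Truncation.** Let $H=\mathrm{Sp}_{2n-4}\subset G$ correspond to the last $n-2$ coordinates. Write weights of $G$ as $(\gamma,\xi)$, with $\gamma\in\mathbb Z^2$ and $\xi$ a weight of $H$. Put
$$M^\gamma=\bigoplus_\xi M_{(\gamma,\xi)}.$$
This is an exact functor from $G$-modules to $H$-modules, and it commutes with $\tau$. For dominant $(\gamma,\xi)$ it sends $L(\gamma,\xi)$, $\Delta(\gamma,\xi)$ and $\nabla(\gamma,\xi)$ to $L_H(\xi)$, $\Delta_H(\xi)$ and $\nabla_H(\xi)$ [J2, II.2.11 and II.5.21]. In particular,
$$[M:L(\gamma,\xi)]\le[M^\gamma:L_H(\xi)].\tag{2.1}$$

Call $M$ *bounded by* $\gamma$ if every weight $\eta$ of $M$ satisfies $\eta_1\le\gamma_1$ and $\eta_1+\eta_2\le\gamma_1+\gamma_2$. Comparing weights gives two facts for such $M$.

* Every $H$-primitive vector of $M^\gamma$ is $G$-primitive.
* If $N$ is bounded by $\delta$, then $M\otimes N$ is bounded by $\gamma+\delta$, and $(M\otimes N)^{\gamma+\delta}=M^\gamma\otimes N^\delta$.

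## 3. An obstruction to lifting

Fix a restricted weight $\theta$. If $Q$ is a lift of $Q(\theta)$, then
$$F(M)=\operatorname{Hom}_{G_1}(Q,M)^{(-1)}$$
is an exact functor from $G$-modules to $G$-modules. This functor is a standard tool; see for example [KN, BNPS3]. It satisfies
$$F\bigl(L(\theta)\otimes N^{(1)}\bigr)\cong N,\qquad [F(M):L(\eta)]=[M:L(\theta+p\eta)].\tag{3.1}$$
The second formula follows from Steinberg's tensor product theorem.

For dominant $\eta$, the tensor product of highest weight vectors defines a map
$$\pi_\eta:\Delta(\theta+p\eta)\to L(\theta)\otimes\Delta(\eta)^{(1)}.$$
Call a module *$\eta$-large* if it is a quotient of $\Delta(\theta+p\eta)$ through which $\pi_\eta$ factors.

**Proposition 3.1.** *Let $\nu$ be dominant. Suppose that*

1. *there is a nonzero, non-injective homomorphism $g:\Delta(\omega_2)\to\Delta(\nu)$;*
2. *there is a $\nu$-large module $D$ with an $\omega_2$-large submodule $D'$;*
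3. *$[D:L(\theta+p\omega_2)]\le1$.*

*Then $Q(\theta)$ does not lift.*

*Proof.* Suppose it lifts. We first show that $\Delta(\eta)$ embeds in $F(M)$ whenever $M$ is $\eta$-large.

By (3.1), $\pi_\eta$ induces a map $F(M)\to\Delta(\eta)$ whose image has $L(\eta)$ as a composition factor. This map is therefore surjective. Again by (3.1), $F(M)$ has no weight greater than $\eta$. So a weight vector lifting the generator of $\Delta(\eta)$ is primitive, and the surjection splits.

We now have two homomorphisms
$$\Delta(\omega_2)\hookrightarrow F(D')\hookrightarrow F(D),\qquad \Delta(\omega_2)\xrightarrow{\,g\,}\Delta(\nu)\hookrightarrow F(D).$$
The first is injective. The second is nonzero and not injective. They are therefore linearly independent, and $[F(D):L(\omega_2)]\ge2$ by (F2). This contradicts hypothesis 3 and (3.1). ∎

## 4. Characteristic two

In this section $p=2$. Let $e_a$, for $a\in\{\pm1,\dots,\pm n\}$, be the standard symplectic basis of $V$. The exterior algebra $\Lambda V$ is commutative, with basis $e_A=\prod_{a\in A}e_a$.

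Each $\Lambda^iV$ is a tilting module [Do2, Appendix A]. We may therefore identify $\Delta(\omega_i)$ with the submodule generated by $e_1\cdots e_i$. The elements
$$\sigma=\sum_{i=1}^n e_ie_{-i}\in\Lambda^2V,\qquad \Omega=\sum_a e_a\otimes e_{-a}\in\Lambda V\otimes\Lambda V$$
are invariant. The module $\Delta(\omega_2)$ is the kernel of the contraction $\Lambda^2V\to k$. For even $n$, its radical is $k\sigma$.

### 4.1. A module of highest weight $2\omega_2$

For $n\ge3$, let $I_n\subset\Lambda^3V\otimes\Lambda^3V$ be the submodule generated by
$$u_n=\Omega\,(e_1e_2\otimes e_1e_2)=\sum_{|c|\ge3}e_1e_2e_c\otimes e_1e_2e_{-c}.$$
This vector is primitive of weight $2\omega_2$. The module $I_n$ is spanned by the vectors $\Omega(x\otimes x)$, where $x=\sum x_{ab}e_ae_b$ runs over the orbit $\mathcal O$ of $e_1e_2$. The coefficient of $e_A\otimes e_B$ in $\Omega(x\otimes x)$ is
$$f_{A,B}(x)=\sum_{a\in A,\ -a\in B}x_{A\setminus\{a\}}\,x_{B\setminus\{-a\}}.$$
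Thus $I_n^*$ is the span of the functions $f_{A,B}$ on $\mathcal O$.

Put $d_i=x_{i,-i}$ and $s_{ab}=x_{ab}x_{-a,-b}$, so that $s_{ab}=s_{-a,-b}$. Isotropy and the Plücker relations give, on $\mathcal O$,
$$\sum_i d_i=0,\qquad s_{i,-j}=s_{ij}+d_id_j\quad(i\ne j).\tag{4.1}$$
The following table lists all pairs $(A,B)$ of weight zero. The last row uses (4.1).

| $A$ | $B$ | $f_{A,B}$ |
|---|---|---|
| $\{a,b,c\}$, with distinct absolute values | $-A$ | $s_{ab}+s_{ac}+s_{bc}$ |
| $\{i,-i,c\}$ | $\{j,-j,-c\}$, with $j\ne i$ | $d_id_j$ |
| $\{i,-i,c\}$ | $\{i,-i,-c\}$ | $d_i^2+d_id_{\lvert c\rvert}$ |

**Lemma 4.1.** *For $n\ge3$, there is a homomorphism $I_n\to\Delta(\omega_2)^{(1)}$ sending $u_n$ to a nonzero highest weight vector.*

*Proof.* Every square $x_{ab}^2$ is a linear combination of the $f_{A,B}$. For $b=-a$, add entries from the last two rows of the table. For $b\ne-a$, choose $c$ with $|c|\ne|a|,|b|$; then $x_{ab}^2=f_{\{a,b,c\},\{a,b,-c\}}$.

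So the rule $\Omega(x\otimes x)\mapsto\sum x_{ab}^2e_ae_b$, for $x\in\mathcal O$, extends to a linear map $I_n\to\Delta(\omega_2)^{(1)}$. This map is equivariant on a $G$-stable spanning set, hence equivariant. ∎

**Lemma 4.2.** *Let $n=4$ and $I=I_4$. Then:*

1. *$[I:k]=1$;*
2. *$I$ contains a nonzero invariant vector $w$;*
3. *$I$ embeds in $V\otimes\Delta(2,2,1,0)$.*

*Proof.* Let $\mathcal A$ be the direct sum of two six-dimensional spaces. The first is the degree-two part of $k[d_1,\dots,d_4]/(\sum d_i)$. The second has formal basis $s_{ij}$, for $1\le i<j\le4$.

Using (4.1), write the entries of the table as elements of $\mathcal A$, and let $\mathcal B$ be their span. Then $\mathcal B$ surjects onto the dual of the zero weight space $I_0$. Modulo the first summand, $\mathcal B$ is spanned by the four elements $s_{ij}+s_{il}+s_{jl}$, whose sum is zero. Hence
$$\dim I_0\le\dim\mathcal B\le9.$$

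Let $K$ be the kernel of the surjection $I\to\Delta(\omega_2)^{(1)}$. The function $f_{\{1,2,4\},\{1,3,-4\}}=x_{12}x_{13}$ is nonzero on $\mathcal O$, so $(2,1,1,0)$ is a weight of $I$. It is not a weight of $\Delta(\omega_2)^{(1)}$, and it is the largest dominant weight strictly below $2\omega_2$. So $L(2,1,1,0)$ is a composition factor of $K$.

This simple module has dimension $246$ [Lü]. The Weyl orbits of the nonzero dominant weights $\le(2,1,1,0)$ have sizes $96$, $8$, $16$ and $24$. Its zero weight space therefore has dimension congruent to $6$ modulo $8$, and so at least $6$. The zero weight space of $\Delta(\omega_2)^{(1)}$ has dimension $3$.

It follows that $\dim I_0=9$, that $\mathcal B\cong I_0^*$, and that $K$ has no trivial composition factor. This proves (1).

Consider the linear form on $\mathcal A$ given by setting every $d_i$ and every $s_{ij}$ equal to $1$. By (4.1) it sends $s_{i,-j}$ to $0$. It takes the values $1,1,0$ on the three rows of the table. Since $\mathcal B\cong I_0^*$, the weight-zero tensor with these coefficients lies in $I$. This tensor is
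$$w=\sum_{|A|=3}e_A\otimes e_{-A}+\Omega(\sigma\otimes\sigma),$$
because the two summands have coefficients $1,0,1$ and $0,1,1$ on the three rows. Both summands are invariant. This proves (2).

Let $C$ be the submodule generated by $e_1e_2e_3\otimes e_1e_2e_3$. It contains $e_1e_2y\otimes e_1e_2y$ for every $y\in\langle e_{\pm3},e_{\pm4}\rangle$. Adding these vectors for $y=e_c,\ e_{-c},\ e_c+e_{-c}$ and $c=3,4$ gives $u_4$. Thus $I\subset C$.

Comultiplication on the first factor embeds $C$ in $V\otimes\Lambda^2V\otimes\Lambda^3V$. It sends the generator of $C$ into $V\otimes M$, where $M$ is generated by the highest weight vector $e_1e_2\otimes e_1e_2e_3$. By (F3), $M\cong\Delta(2,2,1,0)$. This proves (3). ∎

### 4.2. Proof of Theorem A(1)

Let $G=\mathrm{Sp}_{12}$ and $H=\mathrm{Sp}_8$, and let $V_H$ be the natural module of $H$. We apply Proposition 3.1 with $\theta=(2,1,0,0,0,0)$ and $\nu=\omega_4$.

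*Hypothesis 1.* The vector $\sigma e_1e_2=e_1e_2\sum_{i\ge3}e_ie_{-i}$ is nonzero and lies in $e_1e_2\,\Delta_H(\omega_2)\subset\Delta(\omega_4)$. So multiplication by $\sigma$ is a nonzero map $g:\Delta(\omega_2)\to\Delta(\omega_4)$. It kills $\sigma$, because $\sigma^2=0$.

*The module $D$ and hypothesis 3.* Put
$$E=\Delta(\omega_3)\otimes\Delta(3,2,2,2,1,0).$$
This module is bounded by $(4,3)$, and $E^{(4,3)}=V_H\otimes\Delta_H(2,2,1,0)$. By Lemma 4.2(3), we may regard $I$ as a submodule of $E^{(4,3)}$. Its generator is $G$-primitive of weight $\theta+2\omega_4$, and so gives a map $\iota:\Delta(\theta+2\omega_4)\to E$.

Let $D$ be the image of
$$(\iota,\pi_{\omega_4}):\Delta(\theta+2\omega_4)\to E\oplus\bigl(L(\theta)\otimes\Delta(\omega_4)^{(1)}\bigr).$$
Then $D$ is $\omega_4$-large. Its truncation $D^{(4,3)}$ is the image of $\Delta_H(2\omega_2)$ in $I\oplus\Delta_H(\omega_2)^{(1)}$. By Lemma 4.1, the first projection identifies this image with $I$. Hypothesis 3 now follows from (2.1) and Lemma 4.2(1).

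*Hypothesis 2.* Let $D'\subset D$ be generated by the vector of $D^{(4,3)}$ corresponding to $w$. This vector is primitive of weight $\theta+2\omega_2$. The module $D'$ maps onto the submodule $\langle w\rangle$ of $E$ generated by $w$. It therefore suffices to show that $\langle w\rangle$ is $\omega_2$-large.

The invariant $w$ is the image of a nonzero invariant $w'\in V_H\otimes V_H$ under $1\otimes\phi$, for some nonzero map $\phi:V_H\to\Delta_H(2,2,1,0)$. By (F4), $\phi$ extends to a map
$$\Delta(\beta)\to\Delta(3,2,2,2,1,0),\qquad \beta=(3,2,1,0,0,0)=\omega_3+\theta.$$
The set $S(\beta)=\{1,2,3,5,7,9\}$ has strictly the smallest sum among all sets of five odd positive integers and one even positive integer. By (F1), $\Delta(\beta)$ is simple, so this extension is injective. Hence $\langle w\rangle$ is isomorphic to the submodule generated by
$$w'\in(\Delta(\omega_3)\otimes\Delta(\beta))^{(4,3)}=V_H\otimes V_H.$$

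The canonical map $\Delta(\beta)\to\Delta(\omega_3)\otimes L(\theta)$ is an isomorphism on $(3,2)$-truncations. After tensoring with $\Delta(\omega_3)$, it sends $w'$ to a nonzero multiple of
$$u_6\otimes v_\theta\in I_6\otimes L(\theta),$$
where $v_\theta$ is a highest weight vector. By Lemma 4.1, this vector maps to the product of highest weight vectors in $\Delta(\omega_2)^{(1)}\otimes L(\theta)$. So $\langle w\rangle$ is $\omega_2$-large, and Proposition 3.1 applies. ∎

## 5. Some decomposition numbers in odd characteristic

In Sections 5–7, $p$ is odd. Write $\operatorname{ord}$ for the $p$-adic valuation.

Jantzen's sum formula [J2, II.8.19] gives a filtration $\operatorname{rad}\Delta(\xi)=\Delta^1\supset\Delta^2\supset\cdots$ such that
$$J(\xi):=\sum_{i>0}\operatorname{ch}\Delta^i=-\sum_{\alpha>0}\ \sum_{0<c<\langle\xi+\rho,\alpha^\vee\rangle}\operatorname{ord}(c)\,\chi(\xi-c\alpha).$$
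If a simple character has coefficient $0$ or $1$ in $J(\xi)$, then that coefficient is its multiplicity in $\operatorname{rad}\Delta(\xi)$.

For dominant $\xi'$, let $j(\xi,\xi')$ be the coefficient of $\chi(\xi')$ when $J(\xi)$ is written in the basis of Weyl characters. It vanishes unless $\xi'<\xi$ and the two weights have the same type.

The terms of the formula change the entries of $\xi+\rho$ in one of three ways:

* $u\mapsto u-2c$, with $0<c<u$;
* $(u,z)\mapsto(u-c,z-c)$, with $0<c<u+z$;
* $(u,z)\mapsto(u-c,z+c)$, with $0<c<u-z$.

Swapping two entries, or negating one entry, changes the sign of $\chi$.

**Lemma 5.1.** *Suppose $S(\xi')$ is obtained from $S=S(\xi)$ by replacing one element $u$ by $t\notin S$. Then $j(\xi,\xi')=0$ unless $t<u$ and $t\equiv u\pmod2$. In that case put $y_\pm=(u\pm t)/2$, and let $b$ be the number of elements of $S$ strictly between $t$ and $u$. Then*
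$$j(\xi,\xi')=(-1)^b\,(\operatorname{ord}y_+-\operatorname{ord}y_-)\,\bigl(1-|S\cap\{y_+,y_-\}|\bigr).$$

*Proof.* A contributing move must involve $u$. If it also involves $z$, then the new entries must have absolute values $t$ and $z$.

A move of the third kind cannot achieve this, since both new entries lie strictly between the old ones. A move of the second kind must have $c=2z$ or $c=u-z$, and in both cases $z<u$ and $|u-2z|=t$. A move of the first kind must have $|u-2c|=t$. This gives the stated conditions on $t$.

The table lists all contributing moves, with signs taken relative to the sequence in which $t$ occupies the position of $u$. We use $\operatorname{ord}2=0$.

| Old entries | $c$ | New entries | Contribution |
|---|---|---|---|
| $u$ | $y_-$ | $t$ | $-\operatorname{ord}y_-$ |
| $u$ | $y_+$ | $-t$ | $+\operatorname{ord}y_+$ |
| $(u,y_+)$ | $y_-$ | $(y_+,t)$ | $+\operatorname{ord}y_-$ |
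| $(u,y_+)$ | $2y_+$ | $(-t,-y_+)$ | $-\operatorname{ord}y_+$ |
| $(u,y_-)$ | $y_+$ | $(y_-,-t)$ | $-\operatorname{ord}y_+$ |
| $(u,y_-)$ | $2y_-$ | $(t,-y_-)$ | $+\operatorname{ord}y_-$ |

The rows with old entry $y_\pm$ occur exactly when $y_\pm\in S$. Sorting the sequence contributes $(-1)^b$. ∎

We have $S(\omega_i)=\{1,\dots,n+1\}\setminus\{n+1-i\}$. Lemma 5.1 shows that $j(\omega_i,\omega_l)=0$ unless $i-l$ is positive and even. In that case
$$j(\omega_i,\omega_l)=\operatorname{ord}\Bigl(n+1-\frac{i+l}2\Bigr)-\operatorname{ord}\Bigl(\frac{i-l}2\Bigr).\tag{5.1}$$
Indeed, $b$ is odd, and both $y_\pm$ lie in $S$ unless $y_-=t$. If $y_-=t$, then $y_+=2y_-$ and both sides vanish.

This recovers a special case of a theorem of Premet and Suprunenko [PS].

**Lemma 5.2.** *Let $n\le2p$. Then $J(\omega_i)=0$ except in the following cases.*

1. *If $n-i\le p-2$ and $l=2n+2-2p-i\ge0$, then $J(\omega_i)=\operatorname{ch}L(\omega_l)$.*
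2. *If $n=2p$, then $J(\omega_2)=\operatorname{ch}k$.*

*In particular, if $n-l<p$, then $L(\omega_l)$ occurs in no $\Delta(\omega_i)$ with $i\ne l$.*

*Proof.* The first argument of $\operatorname{ord}$ in (5.1) is at most $n$, and the second is at most $n/2$. So the nonzero values are as follows:

* $j(\omega_i,\omega_l)=1$ for the pairs in (1);
* $j(\omega_2,0)=1$ and $j(\omega_{2p},0)=-1$, when $n=2p$.

In (1) we have $n-l\ge p$. Hence $\Delta(\omega_l)$ is simple unless $n=i=2p$ and $l=2$. In that case $J(\omega_{2p})=\chi(\omega_2)-\chi(0)=\operatorname{ch}L(\omega_2)$. ∎

Let $a_1<a_2<\cdots$ be the positive integers congruent to $\pm1$ modulo $p$:
$$1,\ p-1,\ p+1,\ 2p-1,\ 2p+1,\ \dots$$
Note that $a_{i+2}=a_i+p$. Define $\kappa$ by $S(\kappa)=\{a_1,\dots,a_n\}$. This weight is restricted, and it has strictly the smallest coordinate sum in its type. By (F1),
$$L(\kappa)=\Delta(\kappa)=T(\kappa).$$

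Let $\mathcal D$ be the set of dominant $\xi$ with $S(\xi)\subset\{a_1,\dots,a_{n+2}\}$. The two missing elements are the *holes* of $\xi$. By (F1), the composition factors of $\Delta(\xi)$, for $\xi\in\mathcal D$, have highest weights in $\mathcal D$.

The weights with two consecutive holes are exactly the $\kappa+p\omega_i$; their holes are $a_{n-i+1}$ and $a_{n-i+2}$. Every other weight in $\mathcal D$ is restricted.

**Proposition 5.3.** *Let $n\le2p$, $\xi\in\mathcal D$ and $0\le l\le n$. Then*
$$[\Delta(\xi):L(\kappa+p\omega_l)]=\begin{cases}[\Delta(\omega_i):L(\omega_l)]&\text{if }\xi=\kappa+p\omega_i,\\0&\text{if the holes of }\xi\text{ are not consecutive.}\end{cases}$$

*Proof.* We first prove the analogous statement for the sum formula:
$$j(\xi,\kappa+p\omega_l)=\begin{cases}j(\omega_i,\omega_l)&\text{if }\xi=\kappa+p\omega_i,\\0&\text{otherwise.}\end{cases}\tag{5.2}$$
Let $x>y$ be the holes of $\kappa+p\omega_l$, so that $x-y\in\{2,p-2\}$. We may assume that $\xi\ne\kappa+p\omega_l$. Then $S=S(\xi)$ contains one or both of $x,y$.

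*Case 1: $S$ contains exactly one of $x,y$.* Call it $u$, and call the other $u'$. The holes of $\xi$ are $u'$ and some $t$. We claim that the expression in Lemma 5.1 vanishes.

Suppose $\operatorname{ord}y_+\ne\operatorname{ord}y_-$. Then one of $y_\pm$ is divisible by $p$, and so is not in $S$. Call the other $z$. Since $y_++y_-=u$, we have $z\equiv u\pmod p$ and $0<z\le u-p$. Thus $z$ is one of $a_1,\dots,a_{n+2}$, and $z\ne u'$.

Also $z\ne t$. Indeed $y_+>t$, and $y_-=t$ would give $y_+=2y_-$, hence equal valuations. So $z\in S$, and the last factor in Lemma 5.1 is zero.

This agrees with (5.2), because $\xi=\kappa+p\omega_i$ falls under this case only when $i-l=\pm1$.

*Case 2: $S$ contains both $x$ and $y$.* A contributing move involves exactly these two entries and has $p\mid c$. Since $x-y<p$, it is of the second kind.

The integers $x-c$ and $y-c$ are consecutive among all integers congruent to $\pm1$. They have distinct absolute values, so they have the same sign. Hence the holes $t>s$ of $\xi$ are consecutive, with $t-s=x-y$ and $t<x$. Since $2\ne p-2$, this means that $\xi=\kappa+p\omega_i$ with $i-l$ positive and even.

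For such $\xi$ there are exactly two moves:
$$c=x-t=p\,\frac{i-l}2,\qquad c=x+s=p\Bigl(n+1-\frac{i+l}2\Bigr).$$
They give the entries $(t,s)$ and $(-s,-t)$ respectively. Sorting after the first move is an even permutation, since $t$ and $s$ pass the same entries. So the total is $\operatorname{ord}(x+s)-\operatorname{ord}(x-t)$, which equals (5.1). This proves (5.2).

Now use induction on $\xi$. By (5.2) and the inductive hypothesis, the coefficient of $\operatorname{ch}L(\kappa+p\omega_l)$ in $J(\xi)$ is zero unless $\xi=\kappa+p\omega_i$. In that case it equals the coefficient of $\operatorname{ch}L(\omega_l)$ in $J(\omega_i)$. By Lemma 5.2 this coefficient is $0$ or $1$, so it determines both multiplicities. ∎

## 6. A tensor product

Let $n=2m\le2p$. Call a dominant weight $\zeta$ *full* if
$$\{p,2p,\dots,mp\}\subset S(\zeta)\subset\{1,\dots,(m+1)p-1\}.$$
Full weights are restricted. By (F1), if $\zeta$ is full, then every composition factor of $\Delta(\zeta)$ has full highest weight. Note that $(m+1)p-1=a_{n+2}$.

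Let $Y=T(\omega_m)$. Its weights have entries in $\{0,\pm1\}$, with at most $m$ nonzero entries. Those with exactly $m$ nonzero entries have multiplicity one. Let $\Theta(M)$ be the summand of $Y\otimes M$ of the type of $\kappa$. The functor $\Theta$ is exact.

For full $\zeta$, Brauer's formula $\operatorname{ch}Y\cdot\chi(\zeta)=\sum_\eta\dim Y_\eta\,\chi(\zeta+\eta)$ gives the following rule.

> **(∗)** The Weyl sections of $\Theta\Delta(\zeta)$ are obtained by changing each of $p,2p,\dots,mp$ in $S(\zeta)$ by $\pm1$, and discarding results with a repeated entry. Each occurs once, and its highest weight lies in $\mathcal D$.

Indeed, all $m$ multiples of $p$ must move, so no other entry can move. The resulting sequence is positive and weakly decreasing, so no signs arise.

Fix $d$ with $0\le d<m$ and $2d<p$. Put
$$\lambda=\kappa+p\omega_{n-2d}.$$
Its holes are $dp+1$ and $(d+1)p-1$. Define a full weight $\mu$ by changing $S(\lambda)$ as follows. For each $i=1,\dots,m$, replace $ip+1$ by $ip$ if $i\ne d$, and replace $ip-1$ by $ip$ if $i=d$.

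Theorems A and B use only $d=0$. In that case
$$S(\lambda)=\{ip+1,\ (i+1)p-1:1\le i\le m\},\qquad S(\mu)=\{ip,\ (i+1)p-1:1\le i\le m\}.$$

**Proposition 6.1.**

1. *$[\Theta\Delta(\mu):L(\kappa+p\omega_l)]=[\Delta(\omega_{n-2d}):L(\omega_l)]$ for all $l$.*
2. *$L(\lambda)$ does not occur in $\Theta(\operatorname{rad}\Delta(\mu))$. Hence it occurs once in $\Theta L(\mu)$.*
3. *If $d=0$, then $\Delta(\lambda)$ embeds in $\Theta\Delta(\mu)$, and no $L(\kappa+p\omega_l)$ with $l\ne n$ occurs in $\Theta L(\mu)$.*

*Proof.* (1) Apply (∗) to $\mu$. If $i\notin\{d,d+1\}$, then $ip-1\in S(\mu)$, so $ip$ must move up. The sections therefore have holes $dp\pm1$ and $(d+1)p\pm1$, with independent signs. When $d=0$, the first hole is $1$. These holes are consecutive only for the section $\Delta(\lambda)$. Now apply Proposition 5.3.

(2) Let $L(\zeta)$ be a composition factor of $\operatorname{rad}\Delta(\mu)$. Then $\zeta$ is full, $\zeta\ne\mu$ and $|\zeta|\le|\mu|$. By Proposition 5.3 and the last assertion of Lemma 5.2, it suffices to show that $\Delta(\lambda)$ is not a section of $\Theta\Delta(\zeta)$.

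Suppose it is. If $d>0$, then the entry $dp$ must move down, since $dp+1$ is a hole of $\lambda$. It follows, for any $d$, that $|\lambda|-|\zeta|\le|\lambda|-|\mu|$. Equality holds only if every $ip$ with $i\ne d$ moves up, that is, only if $\zeta=\mu$. This is a contradiction.

(3) There are two sections, with highest weights $\lambda$ and $\lambda-(0,\dots,0,2)$. So $\Delta(\lambda)$ is a submodule by (F3). Let $C$ be its image in $N=\Theta L(\mu)$. By (2) and Proposition 5.3, $C\ne0$, so $C$ has simple head $L(\lambda)$.

Suppose that $L'=L(\kappa+p\omega_l)$, with $l\ne n$, occurs in $N$. By (1) and Lemma 5.2 it occurs once, and by Proposition 5.3 it occurs in $C$.

Since $[N:L(\lambda)]=1$, every submodule of $N$ having $L(\lambda)$ as a composition factor contains $C$. So $L'$ lies below $L(\lambda)$ in every composition series of $N$. But $N\cong{}^\tau N$, and duality reverses a composition series. This is a contradiction. ∎

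## 7. Proof of Theorem A(2)

Let $G=\mathrm{Sp}_{4p}$ and $H=\mathrm{Sp}_{4p-4}$. We apply Sections 5 and 6 to $H$, with $m=p-1$ and $d=0$. Thus $\kappa$, $\lambda$, $\mu$, $\mathcal D$, $Y$ and the word "full" all refer to $H$. We have
$$\max S(\kappa)=p^2-p-1,\qquad \max S(\lambda)=p^2-1.$$
Lemma 5.2 shows that $Y=\Delta_H(\omega_{p-1})$. Together with Proposition 5.3, it gives, for $\xi\in\mathcal D$,
$$[\Delta_H(\xi):L_H(\kappa)]=\begin{cases}1&\text{if }\xi\in\{\kappa,\lambda\},\\0&\text{otherwise.}\end{cases}\tag{7.1}$$

Put $\gamma=(p^2-p,(p-1)^2)$ and $\delta=\gamma+(1,1)$. For full $\zeta$, the weight $(\gamma,\zeta)$ is dominant, and
$$S(\gamma,\zeta)=\{p^2+p,\ p^2\}\cup S(\zeta).$$
The weight $\theta$ of Theorem A(2) has $S(\theta)=\{p^2+1,\ p^2-p+1\}\cup S(\kappa)$. Hence
$$\theta+p\omega_2=(\delta,\kappa),\qquad \theta+p\omega_{2p}=(\delta,\lambda).$$

We apply Proposition 3.1 with $\nu=\omega_{2p}$ and $D=\Delta(\delta,\lambda)$. By Lemma 5.2 for $G$, the radical of $\Delta(\omega_{2p})$ is $L(\omega_2)$, and $\Delta(\omega_2)$ is not simple. This gives hypothesis 1. Hypothesis 3 follows from (2.1) and (7.1). Hypothesis 2 follows from the next proposition.

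**Proposition 7.1.** *There is an injective homomorphism $\Delta(\delta,\kappa)\to\Delta(\delta,\lambda)$.*

*Proof.*

**Step 1: a primitive vector for $H$.** By (7.1) and (F2), $L_H(\kappa)$ has no non-split extension with any $L_H(\xi)$, for $\xi\in\mathcal D\setminus\{\lambda\}$. It is therefore a direct summand of $\operatorname{rad}\Delta_H(\lambda)$. Let $w\in\Delta_H(\lambda)$ be its highest weight vector.

Put $R_H=\operatorname{rad}\Delta_H(\mu)$. By Proposition 6.1(3), we can fix an embedding $\Delta_H(\lambda)\subset Y\otimes\Delta_H(\mu)$, and then $w\in Y\otimes R_H$.

By Proposition 6.1(2) and (F1), $L_H(\kappa)$ has no non-split extension with any composition factor of $Y\otimes R_H$. So there is a map $Y\otimes R_H\to L_H(\kappa)$ that is nonzero on $w$. Its adjoint
$$\phi_H:R_H\to Y^*\otimes L_H(\kappa)$$
satisfies $(1\otimes\phi_H)(w)\ne0$.

The image of $\phi_H$ lies in the summand $U_H$ of $Y^*\otimes L_H(\kappa)$ of the type of $\mu$. The module $U_H$ is tilting, because $L_H(\kappa)$ is. Each of its composition factors $L_H(\zeta)$ satisfies
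$$\max S(\zeta)\le\max S(\kappa)+1=p^2-p.\tag{7.2}$$
Since $S(\zeta)$ contains $p-1$ multiples of $p$, the weight $\zeta$ is full.

**Step 2: extending $\phi_H$ to $G$.** Let $\mathcal C$ be the category of $G$-modules whose composition factors all have the form $L(\gamma,\zeta)$ with $\zeta$ full. Its objects are bounded by $\gamma$, and the exact functor $M\mapsto M^\gamma$ kills no nonzero object of $\mathcal C$.

If $\zeta$ is full, then $\Delta(\gamma,\zeta)$ and $\nabla(\gamma,\zeta)$ lie in $\mathcal C$. To see this, let $L(\Xi)$ be a composition factor. By (F1), $S(\Xi)$ contains $p+1$ multiples of $p$, and its maximum is at most $p^2+p$. So it contains all of $p,2p,\dots,p^2+p$. Since $\Xi\le(\gamma,\zeta)$, its two largest elements are $p^2+p$ and $p^2$, as required.

Let $P$ be the parabolic subgroup containing the negative Borel subgroup, with Levi factor $\mathbb G_m^2\times H$. Make $U_H$ a $P$-module by letting $\mathbb G_m^2$ act through $\gamma$ and the unipotent radical act trivially. Put
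$$U=\operatorname{ind}_P^GU_H.$$
By Kempf's vanishing theorem, a good filtration of $U_H$ with sections $\nabla_H(\zeta)$ induces one of $U$ with sections $\nabla(\gamma,\zeta)$. Hence $U\in\mathcal C$. By (F4), the evaluation map identifies $U^\gamma$ with $U_H$.

For $M\in\mathcal C$, the projection $M\to M^\gamma$ is a map of $P$-modules. By Frobenius reciprocity, every $H$-map $M^\gamma\to U_H$ therefore extends to a $G$-map $M\to U$. We use this twice.

First, an isomorphism ${}^\tau U_H\to U_H$ extends to a map ${}^\tau U\to U$. Its kernel and cokernel lie in $\mathcal C$ and have zero truncation, so it is an isomorphism. Thus $U$ has a Weyl filtration.

Second, $R=\operatorname{rad}\Delta(\gamma,\mu)$ lies in $\mathcal C$, and $R^\gamma=R_H$. So $\phi_H$ extends to a map $\phi:R\to U$.

**Step 3: injectivity.** Put $X=\Delta(\omega_{p+1})$, so that $X^{(1,1)}=Y$. By (F4), the embedding of Step 1 extends to a map
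$$\iota:\Delta(\delta,\lambda)\to X\otimes\Delta(\gamma,\mu).$$
The vector $w\in\Delta_H(\lambda)=\Delta(\delta,\lambda)^\delta$ is $G$-primitive, and gives a map
$$f:\Delta(\delta,\kappa)\to\Delta(\delta,\lambda).$$
The image of $\iota f$ lies in $X\otimes R$. By Step 1, the map
$$\psi=(1\otimes\phi)\,\iota f:\Delta(\delta,\kappa)\to X\otimes U$$
is nonzero.

Choose a Weyl filtration of $X\otimes U$, and take the smallest term containing the image of $\psi$. Then $\psi$ induces a nonzero map from $\Delta(\delta,\kappa)$ to a section $\Delta(\Xi)$.

We have $\Xi\ge(\delta,\kappa)$, and $X\otimes U$ is bounded by $\delta$. Hence $\Xi=(\delta,\xi)$ for some $\xi$. Truncating, we see that $\Delta_H(\xi)$ is a section of $Y\otimes U_H$ and has $L_H(\kappa)$ as a composition factor. So $\xi$ has the type of $\kappa$. By (7.2),
$$\max S(\xi)\le p^2-p+1<p^2-1.$$
Thus $\xi\in\mathcal D\setminus\{\lambda\}$, and (7.1) forces $\xi=\kappa$.

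A nonzero endomorphism of a Weyl module is an isomorphism. So $\psi$ is injective, and hence so is $f$. ∎

This proves Theorem A(2).

## 8. The remaining statements

### Larger ranks and higher Frobenius kernels

We use Donkin's truncation theorem ([Do1, Proposition 2.7]; a full proof is in [BNPS3, §2.5]). Let $\xi$ be restricted, and let $\Sigma$ be a set of simple roots, with longest Weyl group element $w_\Sigma$. Take the sum of the weight spaces of $\widehat Q((p-1)\rho+w_0\xi)$ with weights in $(p-1)\rho+\xi-\mathbb N\Sigma$. The theorem says that this sum is the projective indecomposable module $\widehat Q_\Sigma((p-1)\rho+w_\Sigma\xi)$ for the Levi subgroup.

A lift of $Q((p-1)\rho+w_0\xi)$ restricts to $\widehat Q((p-1)\rho+w_0\xi)$ on $G_1T$, and this sum of weight spaces is stable under the Levi subgroup. So if all projective indecomposable modules of the first Frobenius kernel lift for $\mathrm{Sp}_{2n}$, then they lift in every smaller rank. This proves the last assertion of Theorem A for $r=1$.

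Now let $r>1$, and suppose that $Q(\xi)$ does not lift. The module $\mathrm{St}_{r-1}\otimes Q(\xi)^{(r-1)}$ is a projective indecomposable $G_r$-module, where $\mathrm{St}_{r-1}=L((p^{r-1}-1)\rho)$. If $M$ were a lift of it, then $\operatorname{Hom}_{G_{r-1}}(\mathrm{St}_{r-1},M)^{(1-r)}$ would be a lift of $Q(\xi)$. This completes the proof of Theorem A. ∎

### Proof of Theorem B

If (St) holds for $\mathrm{Sp}_{2n}$, then it holds in every smaller rank. To see this, extend a restricted weight by repeating its first entry, and truncate a good filtration to the Levi subgroup as in (F4). We may therefore assume that $n=2p$.

Apply Section 6 with $m=p$ and $d=0$, and put $N=\Theta L(\mu)$. By Proposition 6.1, $N$ has exactly one non-restricted composition factor, counted with multiplicity, namely
$$L(\lambda)=L(\kappa)\otimes L(\omega_{2p})^{(1)}.$$
Choose submodules $A\subset B\subset N$ with $B/A\cong L(\lambda)$. Then $A$ and $N/B$ have only restricted composition factors.

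Suppose that (St) holds, and put
$$Z=\mathrm{St}\otimes\mathrm{St}\otimes T((p-1)\rho-\kappa).$$
Then $Z\otimes A$ and $Z\otimes(N/B)$ have good filtrations. So does $Z\otimes N$, because $N$ is a summand of $Y\otimes L(\mu)$ and $\mu$ is restricted. It follows that $Z\otimes(N/A)$ has a good filtration. The exact sequence
$$0\to Z\otimes L(\lambda)\to Z\otimes(N/A)\to Z\otimes(N/B)\to0$$
now gives $\operatorname{Ext}^2_G(\mathrm{St},Z\otimes L(\lambda))=0$.

The module $T((p-1)\rho-\kappa)\otimes L(\kappa)$ is tilting of highest weight $(p-1)\rho$, so it has $\mathrm{St}$ as a summand. Since $\mathrm{St}$ is self-dual, it is also a summand of $\mathrm{St}^{\otimes3}$. Hence $\mathrm{St}\otimes L(\omega_{2p})^{(1)}$ is a summand of $Z\otimes L(\lambda)$.

As $\mathrm{St}$ is simple and projective over $G_1$, we obtain
$$H^2(G,L(\omega_{2p}))\cong\operatorname{Ext}^2_G\bigl(\mathrm{St},\mathrm{St}\otimes L(\omega_{2p})^{(1)}\bigr)=0.$$
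On the other hand, Lemma 5.2 gives an exact sequence
$$0\to L(\omega_{2p})\to\nabla(\omega_{2p})\to\nabla(\omega_2)\to k\to0.$$
The two middle terms have zero cohomology in all degrees. So $H^2(G,L(\omega_{2p}))\cong k$, a contradiction. ∎

### Proof of Theorem C

Statement (TMC) passes to Levi subgroups [BNPS3, §2.6], so we may assume that $n=p+1$. Apply Section 6 with $d=(p-3)/2$, so that $\lambda=\kappa+p\omega_4$.

Suppose that (TMC) holds. Let $Q$ be the tilting module lifting $Q(\kappa)$, and let $F$ be the associated functor. Put
$$M=F(Y\otimes L(\mu))=\operatorname{Hom}_{G_1}(Q\otimes Y^*,L(\mu))^{(-1)}.$$
The module $Q\otimes Y^*$ is tilting and projective over $G_1$. Under (TMC), it is therefore a direct sum of modules $T((p-1)\rho+\xi)\otimes T(\eta)^{(1)}$ with $\xi$ restricted [J2, II.E.8–E.9]. Each summand contributes $0$ or $T(\eta)^*$ to $M$. So $M$ is tilting.

By (3.1) and Proposition 6.1, $M$ has $L(\omega_4)$ as a composition factor. It is also a quotient of $F(Y\otimes\Delta(\mu))$, whose character is $\chi(\omega_4)$. Hence $T(\omega_4)$ is a summand of $M$, and $\dim T(\omega_4)\le\dim\Delta(\omega_4)$. This forces $\Delta(\omega_4)$ to be simple, contrary to Lemma 5.2. ∎

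## References

[AS] P. N. Achar and P. Sobaje, *Steinberg quotients and Smith–Treumann localization*, arXiv:2606.21697.

[Ba] J. W. Ballard, *Injective modules for restricted enveloping algebras*, Math. Z. 163 (1978).

[BNPS1] C. P. Bendel, D. K. Nakano, C. Pillen and P. Sobaje, *On tensoring with the Steinberg representation*, Transform. Groups 25 (2020).

[BNPS2] The same authors, *Counterexamples to the tilting and $(p,r)$-filtration conjectures*, J. Reine Angew. Math. 767 (2020); arXiv:1901.06687.

[BNPS3] The same authors, *On Donkin's tilting module conjecture II: counterexamples*, Compos. Math. 160 (2024); arXiv:2107.11615.

[BNPS4] The same authors, *On Donkin's tilting module conjecture III: new generic lower bounds*, J. Algebra 655 (2024).

[BNPS5] The same authors, *On Donkin's tilting module conjecture IV: new frontiers*, arXiv:2609.13483.

[Do1] S. Donkin, *On tilting modules for algebraic groups*, Math. Z. 212 (1993).

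[Do2] S. Donkin, *On tilting modules and invariants for algebraic groups*, in: Finite-Dimensional Algebras and Related Topics, Kluwer, 1994.

[DG] S. Donkin and H. Geranios, *On the Humphreys–Verma conjecture for semisimple algebraic groups of rank 2*, arXiv:2606.23954.

[HV] J. E. Humphreys and D. N. Verma, *Projective modules for finite Chevalley groups*, Bull. Amer. Math. Soc. 79 (1973), 467–468.

[J1] J. C. Jantzen, *Darstellungen halbeinfacher Gruppen und ihrer Frobenius-Kerne*, J. Reine Angew. Math. 317 (1980).

[J2] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[KN] T. Kildetoft and D. K. Nakano, *On good $(p,r)$-filtrations for rational $G$-modules*, J. Algebra 423 (2015); arXiv:1403.7011.

[Lü] F. Lübeck, *Small degree representations of finite Chevalley groups in defining characteristic*, LMS J. Comput. Math. 4 (2001), table for type $C_4$.

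[PS] A. A. Premet and I. D. Suprunenko, *The Weyl modules and the irreducible representations of the symplectic group with the fundamental highest weights*, Comm. Algebra 11 (1983).

[So] P. Sobaje, *The Steinberg quotient of a tilting character*, Math. Z. 297 (2021).
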